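\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\title{Brownian and Fractional Brownian Motion from Newton's Equations:
Limit Theorems for a Test-Particle in an Anharmonic Surround
with Heterogeneous Masses}
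\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a test-particle in an infinite line of particles with independent random masses. All particles obey Newton's equations with a nonlinear nearest-neighbour force and start from thermal equilibrium. The dynamics contains no noise and no small parameter. For every Lipschitz force admitting a Gibbs state, and at every temperature, we prove that the rescaled trajectory of the test-particle converges to a Brownian motion. The diffusion coefficient is positive exactly when the mean mass is finite. Neither integrability nor ergodicity is assumed. The result follows from a general theorem: a stationary conserved field in one dimension, with independent initial values and a finite speed of propagation, has a Gaussian space-time limit on the Euler scale. We then turn to anomalous diffusion. A test-particle driven by this surround through a power-law coupling converges to a fractional Brownian motion (fBm), and every Hurst parameter in $(0,1)$ occurs. If instead the masses of the surround follow a power-law profile, the fully interacting test-particle diffuses anomalously at every temperature, and its scaling limits agree with fBm up to an explicit anharmonicity error.

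\medskip
\noindent\textbf{Keywords:} Brownian motion, fractional Brownian motion, anomalous diffusion, tagged particle, anharmonic chain, random masses, Hamiltonian dynamics, equilibrium fluctuations, invariance principle.
\end{abstract}

\section{Introduction}

\textbf{Motivation and aim:}
A dynamical foundation of a diffusion model should explain how the model arises from the mechanics of a test-particle and its surround. Bender, Butko, D'Ovidio and Pagnini~\cite{BBDP} gave such a foundation for fBm with Hurst parameter $H>1/2$ and for related Gaussian processes, using a surround of Brownian particles with different masses. In their model the equations are linear and each surround-particle is driven by its own white noise. The coupling constants tend to zero, so that the reaction of the test-particle on the surround disappears in the limit. Given the masses, the motion is Gaussian before any limit is taken.

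Our aim is to obtain Gaussian diffusion from nonlinear deterministic mechanics, with energy and momentum exactly conserved, and to determine what heterogeneity of the masses does in such a system.

\smallskip
\textbf{Brownian motion without noise, integrability or a small parameter:}
Known derivations of Brownian motion from an interacting Hamiltonian system use either an exact solution or a limiting regime. Exact solutions are available for harmonic chains~\cite{MM} and for hard points of equal mass~\cite{Harris,Spitzer}. Recently, Aggarwal and Nicoletti~\cite{AN} treated the Toda lattice, at densities that are not too large, by means of its integrable structure. For hard spheres, Bodineau, Gallagher and Saint-Raymond~\cite{BGS} obtained Brownian motion in a limit of vanishing density. For general anharmonic chains, normal diffusion of a tagged particle is supported by simulations and by fluctuating hydrodynamics~\cite{RDNS}.

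Theorem~\ref{thm:BM} establishes the Brownian limit for every nearest-neighbour potential with a Lipschitz derivative, at fixed temperature and pressure, with equal or independent random masses. It covers non-convex chains and a gas of soft rods with different masses. We know of no earlier result of this kind for a Hamiltonian system at fixed density and temperature in which all particles interact and which is not exactly solvable.

\smallskip
\textbf{Gaussian fluctuations without an ergodic hypothesis:}
The usual route to such a theorem is to show that equilibrium fluctuations follow the linearized Euler equations~\cite{Spohn}. This requires knowing that there are no hidden conserved quantities, and for anharmonic chains it has been carried out after adding noise~\cite{OX}. Doyon~\cite{Doyon} proved a hydrodynamic projection principle for two-point functions which allows unknown conserved quantities. There the Euler limit is defined as a Banach limit, because its existence was not known.

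Theorem~\ref{thm:field} shows that, for a classical conserved field with a light cone, the Euler limit exists and is Gaussian, whatever the other conserved quantities are. The proof rests on two observations. First, the mean ergodic theorem can be applied along every space-like line, and the resulting limits determine the two-point function by analytic continuation. Second, the limiting field has independent increments in space. It is therefore infinitely divisible, and its Gaussian marginals force it to be jointly Gaussian.

\smallskip
\textbf{Mass heterogeneity and fractional Brownian motion:}
In contrast to the model of~\cite{BBDP}, independent identically distributed masses never produce superdiffusion in our system. They produce subdiffusion exactly when their mean is infinite. We describe two mechanisms that lead to fBm with any $H\in(0,1)$. In Theorem~\ref{thm:probe}, a test-particle obeying an equation of the type used in~\cite{BBDP} is driven by the Newtonian surround. In Theorem~\ref{thm:graded}, the test-particle belongs to the chain and $H$ is set by a spatial profile of the masses. For fractional kinetics generated by a harmonic heat bath, see~\cite{Kupferman}.

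Our results have the following limits. The Lipschitz condition excludes hard cores, the Toda potential and untruncated quartic potentials. The diffusion coefficient is bounded explicitly from both sides, but is not computed. In Theorem~\ref{thm:probe} the test-particle does not act back on the surround. In Theorem~\ref{thm:graded} it does, but at fixed temperature the limit is identified with fBm only up to an error.

Section~\ref{sec:BM} contains the model, the two main theorems, examples and an outline of the proof. Section~\ref{sec:AD} treats anomalous diffusion. The main theorems are proved in Section~\ref{sec:proofs}, which uses none of the results of Section~\ref{sec:AD}.

\section{Brownian Motion as a Result of Newtonian Dynamics in a Heterogeneous Surround}\label{sec:BM}

Consider particles with masses $m_k>0$ and positions $Y^k_t\in\R$, $k\in\Z$, moving according to
\[
m_k\ddot Y^k_t=\Phi'(Y^{k+1}_t-Y^k_t)-\Phi'(Y^k_t-Y^{k-1}_t).
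\]
The particle with label $0$ is the test-particle, and $X_t:=Y^0_t-Y^0_0$ is its displacement. In terms of the spacings $R^k:=Y^{k+1}-Y^k$ and the velocities $U^k:=\dot Y^k$, the equations read
\begin{equation}\label{system}
\dot R^k_t=U^{k+1}_t-U^k_t,\qquad m_k\dot U^k_t=\Phi'(R^k_t)-\Phi'(R^{k-1}_t),\qquad k\in\Z,
\end{equation}
and $X_t=\int_0^tU^0_s\,ds$. We write $\M:=(m_k)_{k\in\Z}$. The norm of $L^q(\mathbb P)$ is $\|\cdot\|_q$, and the norm of a sequence $h\in\ell^2(\Z)$ is $|h|$. We put $(\nabla h)_k:=h_{k-1}-h_k$, and $\delta^0$ is the indicator of $\{0\}\subset\Z$. The symbol $\simeq$ means that the ratio of the two sides tends to $1$. The scaling parameter $N\ge1$ is real.

\begin{assumption}\label{asmp:Phi}
The potential $\Phi$ is in $C^1(\R)$ and $\Phi'$ is Lipschitz. The temperature $T>0$ is arbitrary, and the pressure $P\in\R$ satisfies $\liminf_{|r|\to\infty}(\Phi(r)+Pr)/|r|>0$.
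\end{assumption}

Let $\pi$ be the probability measure with density proportional to $e^{-(\Phi(r)+Pr)/T}$, and let $\bar r$ and $\chi$ be its mean and variance. Integration by parts gives $\int\Phi'd\pi=-P$ and $\Cov_\pi(r,\Phi')=T$. Hence the two stiffness constants
\[
K_-:=\frac T\chi,\qquad K_+:=\frac{\Var_\pi(\Phi')}{T}=\int\Phi''d\pi
\]
satisfy $0<K_-\le K_+$ by the Cauchy--Schwarz inequality.

\begin{assumption}\label{asmp:m}
The masses are i.i.d.\ with a law $\mu$ supported in $[m_{\min},\infty)$, where $m_{\min}>0$. Their mean $\bar m$ may be infinite.
\end{assumption}

\begin{assumption}\label{asmp:eq}
Given $\M$, the variables $R^k_0$, $U^k_0$, $k\in\Z$, are independent, $R^k_0$ has law $\pi$, and $U^k_0$ has law $\mathcal N(0,T/m_k)$.
\end{assumption}

The solution of~\eqref{system} is constructed in Lemma~\ref{lem:dyn}. It is a deterministic function of the masses and the initial values. We can now state our principal result.

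\begin{theorem}\label{thm:BM}
Under Assumptions~\ref{asmp:Phi}--\ref{asmp:eq} there is a constant $D\ge0$ with the following properties.

\smallskip\noindent
(i) For every $t_0>0$, the processes $X^N:=(N^{-1/2}X_{Nt})_{t\in[0,t_0]}$ converge in distribution in $C[0,t_0]$, as $N\to\infty$, to $\sqrt{2D}\,B$, where $B$ is a standard Brownian motion. The convergence also holds conditionally on the masses: for every bounded continuous functional $G$ on $C[0,t_0]$,
\[
\E[G(X^N)\,|\,\M]\longrightarrow\E[G(\sqrt{2D}\,B)]\quad\text{in probability.}
\]
(ii) We have $\E[X_t^2]/t\to2D$ as $t\to\infty$, and
\begin{equation}\label{eq:Dbounds}
\frac{T}{\sqrt{\bar mK_+}}\le 2D\le\frac{T}{\sqrt{\bar mK_-}}.
\end{equation}
In particular, $D>0$ if and only if $\bar m<\infty$.
\end{theorem}

The displacement $X_t$ is, up to sign, the time-integrated current of the conserved field $R^k$. We deduce Theorem~\ref{thm:BM} from a result on such fields which makes no reference to mechanics.

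\begin{definition}\label{def:adm}
Let $(\zeta_k)_{k\in\Z}$ be independent random elements. A real random field $(\eta^k_t)_{k\in\Z,\,t\in\R}$ is \emph{admissible} if there are constants $C,c,\kappa>0$ such that the following hold.
\begin{enumerate}
\item[(a)] \emph{Equilibrium.} The law of the field is invariant under shifts of $k$ and of $t$. The variable $\eta^k_0$ is a function of $\zeta_k$, with mean $0$ and variance $\chi\in(0,\infty)$.
\item[(b)] \emph{Conservation.} For all $t$ and all finitely supported $h$,
\[
\Big\|\sum_kh_k(\eta^k_t-\eta^k_0)\Big\|_2\le C|t|\,|\nabla h|.
\]
\item[(c)] \emph{Light cone.} For all $k$, $t$ and all integers $n\ge0$,
\[
\big\|\eta^k_t-\E[\eta^k_t\,|\,\zeta_{k-n},\dots,\zeta_{k+n}]\big\|_2\le Ce^{\kappa(c|t|-n)}.
\]
\end{enumerate}
The associated fluctuation field is
\[
\xi^N_t(f):=N^{-1/2}\sum_kf(k/N)\,\eta^k_{Nt},\qquad t\in\R,\quad f\in C_c^\infty(\R).
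\]
\end{definition}

\begin{theorem}\label{thm:field}
(i) For every admissible field there is a measure $\rho$ on $[-2c,2c]$, of total mass $\chi$, such that $\xi^N$ converges in finite dimensional distributions to the centered Gaussian field $\xi$ with
\begin{equation}\label{eq:cov}
\E[\xi_t(f)\xi_s(g)]=\iint f(x+vt)\,g(x+vs)\,dx\,\rho(dv).
\end{equation}
The covariances converge as well.

\smallskip\noindent
(ii) If two fields are admissible with the same $(\zeta_k)$ and are uncorrelated with each other, then their fluctuation fields converge jointly to independent limits.
\end{theorem}

\begin{remark}\label{rem:rho}
For system~\eqref{system}, $\rho$ will always denote the measure associated with $\eta^k_t=R^k_t-\bar r$. The proof gives $2D=\int|v|\,\rho(dv)$. Hydrodynamics predicts that, for a generic anharmonic potential, $\rho$ is carried by $0$ and the two sound velocities. We neither prove nor need this.
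\end{remark}

\begin{example}\label{ex:potentials}
The following systems satisfy Assumption~\ref{asmp:Phi}.

\medskip\noindent
(i) \textbf{A gas of soft rods:} Let $\Phi(r)=\frac\lambda2\max(a-r,0)^2$ with $\lambda,a>0$, and let $P>0$. Rods of length $a$ fly freely and collide elastically with their neighbours. The stiffness $\lambda$ may be arbitrarily large.

\medskip\noindent
(ii) \textbf{Anharmonic chains:} One may take $\Phi(r)=r^2/2+\lambda\cos r$ with any $\lambda\in\R$. One may also take any Fermi--Pasta--Ulam--Tsingou potential, continued by convex parabolas outside an arbitrarily large interval.

\medskip\noindent
(iii) \textbf{Low temperature:} Suppose in addition that $\Phi(r)+Pr$ has a unique global minimum $r_*$, that $\Phi$ is $C^2$ near $r_*$, and that $\Phi''(r_*)>0$. By Laplace's method, $K_\pm\to\Phi''(r_*)$ as $T\to0$. For $\bar m<\infty$, the bounds~\eqref{eq:Dbounds} then give $2D\simeq T/\sqrt{\bar m\Phi''(r_*)}$.
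\end{example}

\begin{remark}[\textbf{Random diffusion coefficient}]
Suppose that $(T,P,\mu)$ varies randomly from one realization of the surround to another. Conditioning on these parameters, as in~\cite[Section~3]{BBDP}, shows that $X^N$ converges to $\sqrt{2D}\,B$, where $D=D(T,P,\mu)$ is random and independent of $B$.
\end{remark}

The proof of Theorems~\ref{thm:BM} and~\ref{thm:field} has four steps.

\medskip\noindent
\textbf{Step 1}: We sum the field along a space-like line and let the line move in time. The correlation function of this sum is positive definite, so its time average converges. Varying the slope of the line and using analyticity, we obtain convergence of the covariances to~\eqref{eq:cov}.

\medskip\noindent
\textbf{Step 2}: Every subsequential limit of $\xi^N$ defines an isometry on $L^2(dx\otimes\rho)$. The light cone implies that functions living on disjoint $x$-intervals are mapped to independent variables. Infinite divisibility and Gaussianity follow.

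\medskip\noindent
\textbf{Step 3}: We approximate $X^N_t$ by $\xi^N_t(f)-\xi^N_0(f)$ and prove tightness.

\medskip\noindent
\textbf{Step 4}: We compare the mean square displacement with that of two harmonic chains, which gives~\eqref{eq:Dbounds}.

\section{Fractional Brownian Motion as a Result of Long-Range Coupling or of Graded Masses}\label{sec:AD}

We first consider an external test-particle with mass $M>0$, position $\widehat X$ and velocity $V$. As in~\cite{BBDP}, it is driven by the velocities of the surround-particles:
\begin{equation}\label{eq:probe}
M\dot V_t=\sum_k\beta_kU^k_t-\alpha V_t,\qquad V_0=0,\qquad \widehat X_t=\int_0^tV_s\,ds,
\end{equation}
where $\alpha>0$. The independent Ornstein--Uhlenbeck velocities to which the model of~\cite{BBDP} reduces are here replaced by the solution of~\eqref{system}. The constants do not depend on $N$. For $h\in\ell^2(\Z)$ we write $\hat h(p):=\sum_kh_ke^{ikp}$, $|p|\le\pi$.

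\begin{assumption}\label{asmp:beta}
The sequence $\beta\in\ell^2(\Z)$ is real. For some $H\in(0,1)$, the function $|p|^{H-1/2}\hat\beta(p)$ is bounded and tends to a constant $C_\beta>0$ as $p\to0$.
\end{assumption}

An example is $\hat\beta(p)=|2\sin(p/2)|^{1/2-H}$. For $H=1/2$ this is $\beta=\delta^0$. For $H\ne1/2$ the coefficients decay like $|k|^{H-3/2}$. Put
\begin{equation}\label{eq:sigmabeta}
\sigma_\beta^2:=\frac{C_\beta^2}{\Gamma(2H+1)\sin(\pi H)}\int|v|^{2H}\rho(dv),
\end{equation}
and let $B^H$ denote an fBm with $\E[(B^H_t)^2]=t^{2H}$.

\begin{theorem}\label{thm:probe}
Under Assumptions~\ref{asmp:Phi}--\ref{asmp:eq} and~\ref{asmp:beta}, the processes $(N^{-H}\widehat X_{Nt})_{t\in[0,t_0]}$ converge in distribution in $C[0,t_0]$ to $\alpha^{-1}\sigma_\beta B^H$. Moreover, $\sigma_\beta>0$ if and only if $\bar m<\infty$.
\end{theorem}

\begin{proof}
Let $Z^N_t:=N^{-H}\int_0^{Nt}\sum_k\beta_kU^k_s\,ds$ for $t\ge0$, and $Z^N_t:=0$ for $t<0$. By Lemma~\ref{lem:weights}, $Z^N$ converges in distribution to $\sigma_\beta B^H$. Solving~\eqref{eq:probe} gives
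\[
\alpha N^{-H}\widehat X_{Nt}=\int_0^\infty e^{-u}Z^N_{t-Mu/(\alpha N)}\,du.
\]
The averaging operator on the right tends to the identity uniformly on compact sets of paths starting at $0$. Since $(Z^N)$ is tight, the convergence follows. Finally, $\sigma_\beta>0$ if and only if $2D=\int|v|\rho(dv)>0$, and Theorem~\ref{thm:BM}~(ii) applies.
\end{proof}

We now return to the particle with label $0$ in~\eqref{system} and let the masses depend on the distance from it.

\begin{assumption}\label{asmp:graded}
The masses are deterministic, $m_k\ge m_{\min}/(1+|k|)$ with $m_{\min}>0$, and for some $H\in(0,1)$ and $b>0$,
\[
\sum_{k=1}^nm_k\simeq\sum_{k=1}^nm_{-k}\simeq b\,n^{1/H-1},\qquad n\to\infty.
\]
\end{assumption}

Let $\nu_H(dy):=(1/H-1)|y|^{1/H-2}dy$ and
\begin{equation}\label{eq:cH}
c_H:=\inf\Big\{\int g'(y)^2dy+\int g^2d\nu_H:\ g\in H^1(\R)\text{ compactly supported},\ g(0)=1\Big\}.
\end{equation}
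Then $c_H>0$ and $c_{1/2}=2$. We set
\[
\sigma^2:=\frac{2T}{c_H\,\Gamma(2H+1)\,b^HK_-^{1-H}},\qquad \eps:=\Big(\frac{K_+}{K_-}-1\Big)^{1/2},\qquad M_n:=\sum_{|k|\le n}m_k.
\]
The number $\eps$ measures anharmonicity. It vanishes for a quadratic potential, and it tends to $0$ with $T$ in Example~\ref{ex:potentials}~(iii).

\begin{theorem}\label{thm:graded}
Under Assumptions~\ref{asmp:Phi},~\ref{asmp:eq} and~\ref{asmp:graded}, the processes $(N^{-H}X_{Nt})_{t\ge0}$ are tight in $C[0,\infty)$. Let $Z$ be any of their limit points as $N\to\infty$.

\smallskip\noindent
(i) For every $z>0$,
\[
\Big(\frac{K_-}{K_+}\Big)^{1-H}\le\frac{\int_0^\infty e^{-zt}\,\E[Z_t^2]\,dt}{\int_0^\infty e^{-zt}\sigma^2t^{2H}dt}\le1.
\]
(ii) The process $Z$ can be coupled with an fBm $B^H$ so that
\[
\|\sigma^{-1}Z_t-B^H_t\|_2\le C_H\,\eps^H\,t^H,\qquad t\ge0,
\]
where $C_H$ depends only on $H$.
\end{theorem}

\begin{proof}
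Fix $n\ge0$ and put $a_k:=m_k/M_n$ for $|k|\le n$ and $a_k:=0$ otherwise. Then $\delta^0=a+\nabla h$, where $h$ is supported in $[-n,n-1]$ and $|h_k|\le1$. By~\eqref{system},
\begin{equation}\label{eq:block}
X_t=\sum_kh_k(R^k_t-R^k_0)+\int_0^t\sum_ka_kU^k_s\,ds.
\end{equation}
By stationarity (Lemma~\ref{lem:dyn}), the integrand has law $\mathcal N(0,T/M_n)$, and the spacings at a fixed time are i.i.d. Hence $\|X_t\|_q\le C_q(\sqrt n+t/\sqrt{M_n})$ for every $q\ge2$. The choice $n=\lfloor t^{2H}\rfloor$ gives $\|X_t\|_q\le C_qt^H$ for all $t\ge0$. Since $X$ has stationary increments, Kolmogorov's criterion gives tightness. The same bound shows that second moments and their Laplace transforms converge along a convergent subsequence. Statement~(i) is then a consequence of Lemmas~\ref{lem:sandwich} and~\ref{lem:string}.

For~(ii), let $\Psi(r):=\Phi'(r)+P-K_-(r-\bar r)$. The identities following Assumption~\ref{asmp:Phi} give
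\[
\int\Psi\,d\pi=0,\qquad\int\Psi^2d\pi=T(K_+-K_-)=TK_-\eps^2.
\]
Let $\tilde\pi:=\mathcal N(\bar r,\chi)$, so that $(\log d\pi/d\tilde\pi)'=-\Psi/T$. Talagrand's inequality~\cite{Talagrand} and the Gaussian logarithmic Sobolev inequality~\cite{Gross} bound the quadratic Wasserstein distance:
\[
W_2(\pi,\tilde\pi)^2\le2\chi\int\log\frac{d\pi}{d\tilde\pi}\,d\pi\le\chi^2\int(\Psi/T)^2d\pi=\chi\eps^2.
\]
Take i.i.d.\ optimally coupled pairs $(R^k_0,\widetilde R^k_0)$, independent of the velocities, and put $\widetilde U^k_0:=U^k_0$. Let $(\widetilde R,\widetilde U)$ solve~\eqref{system} with the same masses and the potential $K_-(r-\bar r)^2/2$. Its test-particle $\widetilde X$ is a centered Gaussian process with stationary increments. Both stiffness constants of this chain equal $K_-$. By~(i) and uniqueness of Laplace transforms, $(N^{-H}\widetilde X_{Nt})_{t\ge0}$ converges to $\sigma B^H$.

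We compare the two chains on a finite ring containing $[-n,n]$, as in Lemma~\ref{lem:dyn}. Use the coordinates $w:=(\sqrt{K_-}(R^k-\bar r),\sqrt{m_k}U^k)_k$, define $\tilde w$ in the same way, and put $\psi:=(\Psi(R^k)/\sqrt{K_-},0)_k$. The equations become $\dot w=A(w+\psi)$ and $\dot{\tilde w}=A\tilde w$, with a deterministic skew-symmetric matrix $A$. Duhamel's formula gives
\[
\int_0^t(w_s-\tilde w_s)\,ds=\int_0^te^{sA}(w_0-\tilde w_0)\,ds+\int_0^t\big(e^{(t-s)A}-I\big)\psi_s\,ds.
\]
Each of the vectors $w_0-\tilde w_0$ and $\psi_s$ has independent centered coordinates of variance at most $T\eps^2$. The matrices $e^{sA}$ are orthogonal, and $\sum_ka_kU^k$ is the scalar product of $w$ with a vector of length $M_n^{-1/2}$. Thus
\[
\Big\|\int_0^t\sum_ka_k(U^k_s-\widetilde U^k_s)\,ds\Big\|_2\le3\eps t\sqrt{T/M_n}.
\]
By Lemma~\ref{lem:dyn} this bound passes to the infinite system. Applying~\eqref{eq:block} to both chains, we obtain
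\[
\|X_t-\widetilde X_t\|_2\le4\sqrt{2n\chi}+3\eps t\sqrt{T/M_n}.
\]
If $\eps=0$, take $n=0$. Otherwise take $n=\lfloor(\eps^2t^2K_-/b)^H\rfloor$. In both cases,
\[
\limsup_{t\to\infty}t^{-H}\|X_t-\widetilde X_t\|_2\le C_H\eps^H\sigma.
\]
Passing to a joint limit point of the two rescaled processes and using Fatou's lemma proves~(ii).
\end{proof}

\begin{example}
(i) \textbf{Subdiffusion and superdiffusion from a mass profile:} Let $m_k=(1+|k|)^\theta$ with $\theta>-1$. Then $H=1/(2+\theta)$, which takes every value in $(0,1)$. In the setting of Example~\ref{ex:potentials}~(iii), the process $(\sigma^{-1}N^{-H}X_{Nt})_{t\ge0}$ approaches $B^H$ in finite dimensional distributions when first $N\to\infty$ and then $T\to0$.

\medskip\noindent
(ii) \textbf{Subdiffusion from heavy tails:} Under Assumption~\ref{asmp:m}, let $\mu((y,\infty))\simeq Cy^{-a}$ with $a\in(0,1)$. The quantity $\EE_K(z)$ of Lemma~\ref{lem:sandwich} satisfies
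\[
\tfrac14\min(z^2M_n,K/n)\le\EE_K(z)\le z^2M_n+2K/n,\qquad n\ge1.
\]
For the upper bound use a tent function. For the lower bound distinguish whether or not the trial sequence stays above $1/2$ on $[-n,n]$. Since $n^{-1/a}M_n$ converges in law to a positive variable, Lemma~\ref{lem:sandwich} shows that $\tau^{-1}\int_0^\infty e^{-t/\tau}\E[X_t^2|\M]\,dt$ is of exact order $\tau^{2a/(1+a)}$ in probability as $\tau\to\infty$.
\end{example}

\section{Proof of Theorems~\ref{thm:BM} and~\ref{thm:field}}\label{sec:proofs}

Throughout this section, $C$ denotes constants that do not depend on $N$, $n$, $k$ or the time variables. We begin with the construction of the dynamics and its light cone. The argument is classical, see~\cite{LLL,MPPT}. The \emph{$n$-th ring} is system~\eqref{system} for $|k|\le n$, with indices taken modulo $2n+1$ and with the given masses and initial values.

\begin{lemma}\label{lem:dyn}
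Let Assumptions~\ref{asmp:Phi} and~\ref{asmp:eq} hold, and let $m_k\ge m_{\min}/(1+|k|)$.

\smallskip\noindent
(i) As $n\to\infty$, each coordinate of the $n$-th ring converges locally uniformly in time, almost surely and in $L^2$. The limit solves~\eqref{system} and, given $\M$, is stationary in time. It is the only solution for which $\sup_{|s|\le t}(|R^k_s|+\sqrt{m_k}|U^k_s|)$ grows at most polynomially in $k$ for every $t$.

\smallskip\noindent
(ii) Under Assumption~\ref{asmp:m}, the field $\eta^k_t:=R^k_t-\bar r$ is admissible with $\zeta_k:=(m_k,R^k_0,U^k_0)$.
\end{lemma}

\begin{proof}
The vector field of a ring is Lipschitz and divergence free, and it conserves
\[
\sum_k\big(m_k(U^k)^2/2+\Phi(R^k)+PR^k\big).
\]
By Liouville's theorem, which extends to Lipschitz $\Phi'$ by mollification, every ring is stationary given $\M$.

Put $W^k:=\sqrt{m_k}U^k$ and $\Lambda_n:=2(1+\operatorname{Lip}\Phi')\max_{|k|\le n}m_k^{-1/2}$, so that $\Lambda_n\le C\sqrt n$. Take two families which satisfy~\eqref{system} for $|k|<n$ and have the same initial values. Let $e_j(s)$ be the largest absolute difference between their coordinates $R^k_s$, $W^k_s$ with $|k|\le j$. For $j<n$ we have $e_j(s)\le\Lambda_n|\int_0^se_{j+1}(u)\,du|$. By iteration,
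\begin{equation}\label{eq:iter}
\sup_{|s|\le t}e_j(s)\le\Lambda_n\frac{(\Lambda_nt)^{n-j-1}}{(n-j-1)!}\int_{-t}^te_n(s)\,ds.
\end{equation}
For fixed $j$ and $t$, the factor in front of the integral decays faster than exponentially in $n$. This proves uniqueness. For the rings $n$ and $n+1$, stationarity gives $\|e_n(s)\|_2\le C\sqrt n$. The differences are therefore summable in $L^2$, and the rings converge to a stationary solution. The equations and stationarity yield $\E\sup_{|s|\le t}(|R^k_s|+|W^k_s|)\le C(1+t\sqrt{1+|k|})$. Polynomial growth follows from the Borel--Cantelli lemma.

For~(ii), uniqueness shows that the solution commutes with shifts of $k$, which gives property~(a). Property~(b) follows from
\begin{equation}\label{eq:cons}
\sum_kh_k(R^k_t-R^k_0)=\int_0^t\sum_k(\nabla h)_kU^k_s\,ds
\end{equation}
and stationarity. Finally, now $\Lambda_n\le\Lambda$ for a constant $\Lambda$. For the rings $n$ and $n+1$, inequality~\eqref{eq:iter} gives
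\[
\|e_0(t)\|_2\le Cn^{3/2}\frac{(\Lambda|t|)^n}{n!}\le Cn^{3/2}3^{-n}e^{3\Lambda|t|}\le Ce^{3\Lambda|t|-n}.
\]
The $n$-th ring depends only on $\zeta_{-n},\dots,\zeta_n$. Summing over all larger rings proves~(c) with $\kappa=1$ and $c=3\Lambda$.
\end{proof}

\subsection{Step 1: Convergence of the covariances}

In Steps~1 and~2, $\eta$ is any admissible field. Put
\[
S(k,t):=\E[\eta^k_t\eta^0_0],\qquad F_N(p,t):=\sum_ke^{-ipk/N}S(k,Nt).
\]
By~(a) and~(b), $S$ is continuous in $t$ and $S(k,-t)=S(-k,t)$.

\begin{lemma}\label{lem:bounds}
For real $p$, the function $F_N(p,\cdot)$ is positive definite and $F_N(p,0)=\chi$. Moreover,
\begin{align}
|S(k,t)|&\le Ce^{\theta(c|t|-|k|)},&&0\le\theta\le\kappa,\label{eq:S}\\
|F_N(p,t)-F_N(p,s)|&\le C|p|\,|t-s|,&&p\in\R,\label{eq:Lip}\\
|F_N(p,t)|&\le Ce^{2c|t||\im p|},&&|\im p|\le\kappa N/2.\label{eq:type}
\end{align}
\end{lemma}

\begin{proof}
For $k\ne0$, the centered variable $\eta^0_0$ is independent of $(\zeta_l)_{|l-k|<|k|}$. So~(c) gives~\eqref{eq:S} with $\theta=\kappa$. The bound $|S|\le\chi$ covers $k=0$ and $\theta=0$, and geometric means give the remaining values of $\theta$.

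Since $F_N(p,t)=F_1(p/N,Nt)$, it suffices to prove the other statements for $N=1$. For real $p$, let $A_n(t):=n^{-1/2}\sum_{k=1}^ne^{-ipk}\eta^k_t$. By~\eqref{eq:S},
\[
\E\big[A_n(t)\overline{A_n(s)}\big]\longrightarrow F_1(p,t-s),\qquad n\to\infty.
\]
Hence $F_1(p,\cdot)$ is positive definite, and $|F_1(p,t)|\le F_1(p,0)=\chi$. By~(b), applied to real and imaginary parts, $\|A_n(t)-A_n(s)\|_2\le C|t-s|(p^2+2/n)^{1/2}$. The Cauchy--Schwarz inequality now gives~\eqref{eq:Lip}.

By~\eqref{eq:S}, $F_1(\cdot,t)$ is analytic for $|\im p|<\kappa$ and is bounded by $Ce^{\kappa c|t|}$ for $|\im p|\le\kappa/2$. On the real axis it is bounded by $\chi$. Hadamard's three lines theorem yields~\eqref{eq:type}.
\end{proof}

The next lemma is the only place where a long-time limit is shown to exist directly. The use of limits along complex lines was suggested by the boundary theory of holomorphic functions of two variables~\cite{AMY}, although we need no result from that theory.

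\begin{lemma}\label{lem:tilt}
For every real $w$ with $|w|\le1/(4c)$ there is a number $d(w)$ such that, for all $z>0$,
\[
\lim_{N\to\infty}\int_0^\infty e^{-zt}F_N(-iwz,t)\,dt=\frac{d(w)}z.
\]
\end{lemma}

\begin{proof}
Define $S_w(s):=\sum_kS(k,s-wk)$. By~\eqref{eq:S}, the $k$-th term is bounded by $Ce^{\kappa(c|s|-3|k|/4)}$. So $S_w$ is continuous, and it is the limit of the covariance functions of the stationary processes
\[
s\longmapsto n^{-1/2}\sum_{k=1}^n\eta^k_{s-wk}.
\]
By Bochner's theorem, $S_w(s)=\int e^{i\omega s}\lambda_w(d\omega)$ with a finite measure $\lambda_w$. Dominated convergence gives
\begin{equation}\label{eq:abel}
\epsilon\int_0^\infty e^{-\epsilon s}S_w(s)\,ds=\int\frac{\epsilon}{\epsilon-i\omega}\,\lambda_w(d\omega)\longrightarrow\lambda_w(\{0\})=:d(w),\qquad\epsilon\downarrow0.
\end{equation}
Now let $\epsilon:=z/N\le2c\kappa$. Then
\begin{align*}
z\int_0^\infty e^{-zt}F_N(-iwz,t)\,dt
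&=\epsilon\sum_k\int_0^\infty e^{-\epsilon(t+wk)}S(k,t)\,dt\\
&=\epsilon\sum_k\int_{wk}^\infty e^{-\epsilon s}S(k,s-wk)\,ds.
\end{align*}
Fubini's theorem applies because~\eqref{eq:S}, with $\theta=\epsilon/(2c)$, bounds the first integrand on the right by $Ce^{-\epsilon t/2-\epsilon|k|/(4c)}$. For $s$ between $0$ and $wk$, the bound~\eqref{eq:S} with $\theta=\kappa$ gives
\[
e^{-\epsilon s}|S(k,s-wk)|\le Ce^{\kappa|k|/2}e^{-3\kappa|k|/4}.
\]
Replacing every lower limit $wk$ by $0$ therefore changes the expression by at most $C\epsilon\sum_k|k|e^{-\kappa|k|/4}$, which tends to $0$. The claim follows from~\eqref{eq:abel}.
\end{proof}

\begin{lemma}\label{lem:cov}
There is a measure $\rho$ on $[-2c,2c]$, of total mass $\chi$, such that
\[
F_N(p,t)\longrightarrow\int e^{-ipvt}\rho(dv),\qquad p,t\in\R.
\]
Moreover, $\E[\xi^N_t(f)\xi^N_s(g)]$ converges to the right-hand side of~\eqref{eq:cov}.
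\end{lemma}

\begin{proof}
By~\eqref{eq:type} and Montel's theorem, every sequence $N\to\infty$ has a subsequence along which $F_N(\cdot,t)$ converges locally uniformly on $\mathbb C$ for all rational $t$. By~\eqref{eq:Lip}, the convergence extends to all $t$ when $p$ is real. By Vitali's theorem, it then holds for all $t$ and all complex $p$. The limit $F$ is entire in $p$ and satisfies~\eqref{eq:Lip} and~\eqref{eq:type}.

For $z>0$, the function
\[
p\longmapsto\int_0^\infty e^{-zt}F(p,t)\,dt
\]
is analytic in the strip $|\im p|<z/(2c)$. By Lemma~\ref{lem:tilt}, the bound~\eqref{eq:type} and dominated convergence, it equals $d(w)/z$ at $p=-iwz$ for all $|w|\le1/(4c)$. These values do not depend on the subsequence. By the identity theorem, neither do the values at real $p$. Uniqueness of Laplace transforms and the symmetry $F(p,-t)=F(-p,t)$ show that $F$ is the same for all subsequences. Hence $F_N\to F$ as $N\to\infty$ through the real numbers.

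For $a>0$ we have $F_{aN}(p,t)=F_N(p/a,at)$, so $F(p,t)=F(p/a,at)$. With the symmetry above and continuity, this gives $F(p,t)=\varphi(pt)$, where $\varphi:=F(\cdot,1)$. On the real line, $\varphi=F(1,\cdot)$ is continuous and positive definite, with $\varphi(0)=\chi$. Thus $\varphi(u)=\int e^{-iuv}\rho(dv)$ for a measure $\rho$ of mass $\chi$. Since $\varphi$ is entire and $|\varphi(u)|\le Ce^{2c|\im u|}$, the Paley--Wiener--Schwartz theorem shows that $\supp\rho\subset[-2c,2c]$.

Finally, put $\hat f(p):=\int f(x)e^{ipx}dx$ and
\[
f_N(p):=\mathbf 1_{\{|p|\le\pi N\}}\,N^{-1}\sum_kf(k/N)e^{ikp/N}.
\]
Then $f_N\to\hat f$ pointwise, and the $L^2$ norms converge by Parseval's identity. So $f_N\to\hat f$ in $L^2(\R)$. Since $|F_N|\le\chi$ for real $p$,
\begin{align*}
\E[\xi^N_t(f)\xi^N_s(g)]&=\frac1{2\pi}\int f_N(p)\overline{g_N(p)}F_N(p,t-s)\,dp\\
&\longrightarrow\frac1{2\pi}\iint\hat f(p)\overline{\hat g(p)}e^{-ipv(t-s)}dp\,\rho(dv).
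\end{align*}
By Plancherel's theorem, this is~\eqref{eq:cov}.
\end{proof}

\subsection{Step 2: Gaussianity of the limiting field}

Let $\K:=L^2(\R^2,dx\otimes\rho)$ and $(\Theta_tf)(x,v):=f(x+vt)$. The right-hand side of~\eqref{eq:cov} is $\langle\Theta_tf,\Theta_sg\rangle_\K$. Let $J$ be an open half-line or $\R$. We say that a pair $(t,f)$, with $f\in C_c^\infty(\R)$, \emph{lies over} $J$ if
\[
\supp f+[-2c|t|,2c|t|]\subset J.
\]
Let $\K_J$ be the subspace of functions in $\K$ that vanish for $x\notin J$.

\begin{lemma}\label{lem:dense}
The functions $\Theta_tf$, with $(t,f)$ lying over $J$, span a dense subspace of $\K_J$.
\end{lemma}

\begin{proof}
These functions belong to $\K_J$, because $\supp\rho\subset[-2c,2c]$. Let $u\in\K_J$ be orthogonal to all of them, and put $u_n(x):=\int v^nu(x,v)\rho(dv)$. Then $u_n\in L^2(J)$. For $f\in C_c^\infty(J)$, the pair $(t,f)$ lies over $J$ when $|t|$ is small. Differentiating $\langle\Theta_tf,u\rangle_\K=0$ at $t=0$ gives
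\[
\int f^{(n)}(x)\,u_n(x)\,dx=0,\qquad n\ge0.
\]
So $u_n$ coincides almost everywhere on $J$ with a polynomial. As $J$ is unbounded and $u_n\in L^2(J)$, we get $u_n=0$. Polynomials are dense in $L^2(\rho)$, since $\rho$ has compact support. Hence $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
The map $(t,f)\mapsto\Theta_tf$ is continuous on $\R\times L^2(\R)$, and Lemma~\ref{lem:cov} gives $\|\xi^N_t(f)-\xi^N_s(g)\|_2\to\|\Theta_tf-\Theta_sg\|_\K$. A diagonal argument over a countable dense set of pairs $(t,f)$ therefore shows that every sequence $N\to\infty$ has a subsequence along which all finite dimensional distributions of $\xi^N$ converge. Let $\xi$ be such a limit. It suffices to show that $\xi$ is centered Gaussian with covariance~\eqref{eq:cov}.

\smallskip
\emph{Marginals and covariance.} By~(a), for fixed $t$ the variable $\xi^N_t(f)$ is a weighted sum of i.i.d.\ variables. Lindeberg's theorem shows that $\xi_t(f)$ has law $\mathcal N(0,\chi\int f^2)$. The second moments converge to that of the limit, so the squares $\xi^N_t(f)^2$ are uniformly integrable along the subsequence. Thus $\xi$ has covariance~\eqref{eq:cov}. By Lemma~\ref{lem:dense} with $J=\R$, the map $\Theta_tf\mapsto\xi_t(f)$ extends to a linear isometry $\mathcal I$ from $\K$ into the square integrable random variables.

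\smallskip
\emph{Independence.} Fix $a\in\R$, and let $(t,f)$ lie over $(a,\infty)$. For some $\delta>0$ we have $\supp f\subset(a+c|t|+\delta,\infty)$. In the definition of $\xi^N_t(f)$, replace each $\eta^k_{Nt}$ by the conditional expectation in~(c), with $n=\lfloor N(c|t|+\delta)\rfloor$. The total error in $L^2$ is $O(\sqrt Ne^{-\kappa\delta N})$. The resulting variable depends only on $(\zeta_l)_{l>aN}$. In the same way, pairs lying over $(-\infty,a)$ lead to functions of $(\zeta_l)_{l<aN}$.

Independence is preserved under limits in distribution. So the variables $\xi_t(f)$ lying over $(a,\infty)$ are jointly independent of those lying over $(-\infty,a)$. By Lemma~\ref{lem:dense},
\begin{equation}\label{eq:indep}
\mathcal I(\K_{(-\infty,a)})\ \text{ and }\ \mathcal I(\K_{(a,\infty)})\ \text{ are independent, for every }a\in\R.
\end{equation}

\emph{Infinite divisibility.} Fix $(t_1,f_1),\dots,(t_d,f_d)$, and let $\Xi:=(\xi_{t_l}(f_l))_{l\le d}$. The functions $\Theta_{t_l}f_l$ are bounded and vanish for $x$ outside a bounded interval. Divide that interval into $n$ equal parts $J_1,\dots,J_n$, and put
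\[
\Xi_{n,j}:=\big(\mathcal I(\mathbf 1_{\{x\in J_j\}}\Theta_{t_l}f_l)\big)_{l\le d}.
\]
Then $\Xi=\sum_{j=1}^n\Xi_{n,j}$ and $\E|\Xi_{n,j}|^2=O(1/n)$, uniformly in $j$. Applying~\eqref{eq:indep} at each division point shows that $\Xi_{n,1},\dots,\Xi_{n,n}$ are independent. By Khintchine's theorem~\cite[Theorem~9.3]{Sato}, a limit of sums of independent, uniformly negligible random vectors is infinitely divisible. Hence $\Xi$ is infinitely divisible.

\smallskip
\emph{Absence of jumps.} Let $\Pi$ be the L\'evy measure of $\Xi$. The L\'evy measure of the $l$-th coordinate of $\Xi$ is the image of $\Pi$ under $y\mapsto y_l$, restricted to $\R\setminus\{0\}$. That coordinate is Gaussian. By uniqueness in the L\'evy--Khintchine formula~\cite[Theorem~8.1]{Sato}, $\Pi(\{y_l\ne0\})=0$. This holds for every $l$, so $\Pi=0$ and $\Xi$ is Gaussian. This proves~(i).

\smallskip
For~(ii), take a joint subsequential limit of the two fluctuation fields, with isometries $\mathcal I$ and $\mathcal I'$, and use a common value of $c$. Since both fields are admissible with the same $(\zeta_k)$, statement~\eqref{eq:indep} holds with the images of both isometries included on each side. The last two paragraphs then apply to vectors $\Xi$ with coordinates from both fields. So the joint limit is Gaussian. Its cross-covariances vanish by uniform integrability.
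\end{proof}

\subsection{Step 3: From the fluctuation field to the test-particle}

We return to system~\eqref{system} under Assumptions~\ref{asmp:Phi}--\ref{asmp:eq}, with $\eta^k_t=R^k_t-\bar r$. For real $\gamma\in\ell^2(\Z)$, put
\[
Z_t(\gamma):=\int_0^t\sum_k\gamma_kU^k_s\,ds.
\]
The series converges in $L^2(ds\otimes\mathbb P)$ on bounded time intervals. The process $Z(\gamma)$ is continuous and has stationary increments, and $X=Z(\delta^0)$.

\begin{lemma}\label{lem:moment}
For $q\ge2$ and $t>0$,
\[
\|Z_t(\gamma)\|_q^2\le C_q\int_{-\pi}^\pi|\hat\gamma(p)|^2\min(t^2,p^{-2})\,dp.
\]
\end{lemma}

\begin{proof}
By stationarity and the Marcinkiewicz--Zygmund inequality, both $\|\sum_kh_k\eta^k_s\|_q$ and $\|\sum_kh_kU^k_s\|_q$ are at most $C_q|h|$. In particular, \eqref{eq:cons} extends to $h\in\ell^2(\Z)$. Write $\gamma=a+\nabla h$, where
\[
\hat a(p):=\hat\gamma(p)\mathbf 1_{\{|p|\le1/t\}},\qquad \hat h(p):=\frac{\hat\gamma(p)}{e^{ip}-1}\mathbf 1_{\{|p|>1/t\}}.
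\]
Then $\|Z_t(\gamma)\|_q\le C_q(t|a|+2|h|)$ by~\eqref{eq:cons}, and Parseval's identity gives the claim.
\end{proof}

\begin{lemma}\label{lem:weights}
Let $\beta$ satisfy Assumption~\ref{asmp:beta}, let $\sigma_\beta$ be given by~\eqref{eq:sigmabeta}, and put $Z^N_t:=N^{-H}Z_{Nt}(\beta)$. Then $Z^N$ converges in distribution in $C[0,t_0]$ to $\sigma_\beta B^H$, and the moments of $Z^N_t$ converge. For every bounded continuous functional $G$,
\[
\E[G(Z^N)\,|\,\M]\longrightarrow\E[G(\sigma_\beta B^H)]\quad\text{in }L^2.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:moment} gives $\|Z^N_t-Z^N_s\|_q\le C_q|t-s|^H$ for all $q\ge2$. This yields tightness, by Kolmogorov's criterion, and uniform integrability of all powers of $Z^N_t$.

For $f\in C_c^\infty(\R)$, let $\gamma^N:=N^{H-1/2}\nabla h^N$, where $h^N_k:=f(k/N)$. By~\eqref{eq:cons},
\[
N^{-H}Z_{Nt}(\gamma^N)=\xi^N_t(f)-\xi^N_0(f).
\]
The functions $N^{1/2-H}\hat\gamma^N(p/N)$ are bounded by $\int|f'|$ and converge to $ip\hat f(p)$. The functions $N^{1/2-H}\hat\beta(p/N)$ are bounded by $C|p|^{1/2-H}$ and converge to $C_\beta|p|^{1/2-H}$. Apply Lemma~\ref{lem:moment} to $\beta-\gamma^N$ and rescale $p$. By dominated convergence,
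\begin{multline}\label{eq:approx}
\limsup_{N\to\infty}\big\|Z^N_t-\xi^N_t(f)+\xi^N_0(f)\big\|_2^2\\
\le C\int_\R\big|C_\beta|p|^{1/2-H}-ip\hat f(p)\big|^2\min(t^2,p^{-2})\,dp.
\end{multline}
For every $\delta>0$, the function $C_\beta|p|^{1/2-H}(ip)^{-1}\mathbf 1_{\{|p|>\delta\}}$ is the Fourier transform of a real function in $L^2(\R)$. We can therefore choose $f_j\in C_c^\infty(\R)$ such that
\[
ip\hat f_j(p)\longrightarrow C_\beta|p|^{1/2-H}\quad\text{in }L^2\big(dp/(1+p^2)\big).
\]
Along this sequence the right-hand side of~\eqref{eq:approx} tends to $0$.

By Theorem~\ref{thm:field}, for fixed $j$ the process $\xi^N_t(f_j)-\xi^N_0(f_j)$ converges in finite dimensional distributions to a centered Gaussian process starting at $0$. Its increments over time intervals of length $\tau$ have variance
\[
\frac1{2\pi}\iint|\hat f_j(p)|^2|e^{ipv\tau}-1|^2dp\,\rho(dv).
\]
Since $\rho$ has compact support, as $j\to\infty$ this tends to
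\[
\frac{C_\beta^2}{2\pi}\iint\frac{|e^{ipv\tau}-1|^2}{|p|^{1+2H}}\,dp\,\rho(dv)=\sigma_\beta^2\tau^{2H}.
\]
Here we used $\int|e^{ip}-1|^2|p|^{-1-2H}dp=2\pi/(\Gamma(2H+1)\sin\pi H)$. Together with~\eqref{eq:approx} and tightness, this proves convergence to $\sigma_\beta B^H$.

For the last statement, take a second copy of the system, marked by primes. It has the same masses and, given $\M$, independent initial values. Both spacing fields are admissible with $\zeta_k:=(m_k,R^k_0,U^k_0,R'^k_0,U'^k_0)$. They are uncorrelated, because given $\M$ they are independent and centered. By Theorem~\ref{thm:field}~(ii) and the argument above, $(Z^N,Z'^N)$ converges to two independent copies of $\sigma_\beta B^H$. Hence
\[
\E\big[\E[G(Z^N)|\M]^2\big]=\E[G(Z^N)G(Z'^N)]\longrightarrow\E[G(\sigma_\beta B^H)]^2.
\]
Since the mean of $\E[G(Z^N)|\M]$ converges to $\E[G(\sigma_\beta B^H)]$, its variance tends to $0$.
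\end{proof}

Taking $\beta=\delta^0$ and $H=1/2$ proves Theorem~\ref{thm:BM}~(i) and the limit $\E[X_t^2]/t\to2D$, with $2D=\int|v|\,\rho(dv)$.

\subsection{Step 4: Bounds on the mean square displacement}

In the next two lemmas the masses are deterministic and satisfy $m_k\ge m_{\min}/(1+|k|)$. For $K,z>0$, put
\begin{gather*}
Q_K(f):=z^2\sum_km_kf_k^2+K\sum_k(f_{k+1}-f_k)^2,\\
\EE_K(z):=\inf\{Q_K(f):\ f\text{ finitely supported},\ f_0=1\}.
\end{gather*}

\begin{lemma}\label{lem:sandwich}
Under Assumptions~\ref{asmp:Phi} and~\ref{asmp:eq}, for every $z>0$,
\[
\frac{2T}{z\,\EE_{K_+}(z)}\le\int_0^\infty e^{-zt}\,\E[X_t^2]\,dt\le\frac{2T}{z\,\EE_{K_-}(z)}.
\]
\end{lemma}

\begin{proof}
Time shifts act as a strongly continuous unitary group on the closed span in $L^2$ of the constants and the variables $U^k_t$, $R^k_t$, $\Phi'(R^k_t)$. Let $\LL$ be its skew-adjoint generator. We omit the time index $0$. The action of $\LL$ on $R^k$ and $U^k$ is given by~\eqref{system}. Put
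\[
G:=(z^2-\LL^2)^{-1}U^0,\qquad I:=\langle U^0,G\rangle=z^2\|G\|_2^2+\|\LL G\|_2^2.
\]
If $\lambda$ is the spectral measure of $U^0$, then $\E[X_t^2]=\int2(1-\cos\omega t)\,\omega^{-2}\lambda(d\omega)$. The Laplace transform of this function is $(2/z)\int(z^2+\omega^2)^{-1}\lambda(d\omega)=2I/z$. It remains to bound $I$.

Let $f$ be finitely supported with $f_0=1$, and let $F:=\sum_kf_km_kU^k$. Then $\langle U^0,F\rangle=T$ and $z^2\|F\|_2^2+\|\LL F\|_2^2=TQ_{K_+}(f)$. Hence
\[
T=z^2\langle G,F\rangle+\langle\LL G,\LL F\rangle\le\sqrt{I\cdot TQ_{K_+}(f)},
\]
which gives the lower bound.

For the upper bound, keep in $Q_{K_-}$ only the sites and bonds inside $[-n,n]$. Let $\EE^n$ be the minimum of this form subject to $f_0=1$. Its minimizer $f^n$ takes values in $[0,1]$. Put
\[
a_k:=\frac{z^2m_kf^n_k}{\EE^n}\quad(|k|\le n),\qquad h_k:=\frac{K_-(f^n_{k+1}-f^n_k)}{\EE^n}\quad(-n\le k<n),
\]
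and extend both sequences by zero. The Euler--Lagrange equation says that $a+\nabla h=\delta^0$. Thus $U^0=G_1+\LL G_2$, where $G_1:=\sum_ka_kU^k$ and $G_2:=\sum_kh_k(R^k-\bar r)$. Since $\chi K_-=T$, we have $z^{-2}\|G_1\|_2^2+\|G_2\|_2^2=T/\EE^n$. Therefore
\[
I=\langle G_1,G\rangle-\langle G_2,\LL G\rangle\le\sqrt{I\cdot T/\EE^n},
\]
that is, $I\le T/\EE^n$. A pointwise limit point $f$ of $(f^n)$ satisfies $Q_{K_-}(f)\le\sup_n\EE^n$. Multiplying $f$ by $\max(1-|k|/j,0)$ does not increase the mass term, and increases $|\nabla f|$ by at most $\sqrt{2/j}$. Hence $\EE_{K_-}(z)\le\sup_n\EE^n$, and the upper bound follows.
\end{proof}

The following asymptotic formula is a standard fact about Krein strings, cf.~\cite{Kasahara}. We include a short proof.

\begin{lemma}\label{lem:string}
Under Assumption~\ref{asmp:graded}, $\EE_K(z)\simeq c_Hb^HK^{1-H}z^{2H}$ as $z\downarrow0$, with $c_H$ as in~\eqref{eq:cH}.
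\end{lemma}

\begin{proof}
Let $\ell:=z^{-2H}$ and $\nu^\ell:=\ell^{1-1/H}\sum_km_k\delta_{k/\ell}$. By assumption, $\nu^\ell\to b\nu_H$ vaguely. If $g$ is the piecewise linear function with $g(k/\ell)=f_k$, then
\[
\ell\,Q_K(f)=\int g^2d\nu^\ell+K\int g'(y)^2dy.
\]
Let $e$ be the infimum of $b\int g^2d\nu_H+K\int g'(y)^2dy$ over the class in~\eqref{eq:cH}. Rescaling $y$ by $(K/b)^H$ shows that $e=c_Hb^HK^{1-H}$.

For $g$ in this class, take $f_k:=g(k/\ell)$. Linear interpolation does not increase $\int g'(y)^2dy$, so $\limsup\ell\,\EE_K(z)\le e$.

Conversely, take approximate minimizers with values in $[0,1]$. Their interpolations have derivatives bounded in $L^2$. Along a subsequence they converge locally uniformly, and their derivatives converge weakly. The limit $g$ satisfies $g(0)=1$ and, along that subsequence,
\[
b\int g^2d\nu_H+K\int g'(y)^2dy\le\liminf\ell\,\EE_K(z).
\]
Multiplying $g$ by $\max(1-|y|/j,0)$ and letting $j\to\infty$ shows that the left-hand side is at least $e$.
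\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:BM}]
It remains to show~\eqref{eq:Dbounds}. If $\bar m<\infty$, the strong law of large numbers shows that Assumption~\ref{asmp:graded} holds almost surely, with $H=1/2$ and $b=\bar m$. By Lemma~\ref{lem:string},
\[
\frac{2z}{\EE_K(z)}\longrightarrow\frac1{\sqrt{\bar mK}}\qquad\text{almost surely, as }z\downarrow0.
\]
The quantity $\EE_K(z)$ is nondecreasing in each mass. Truncating the masses therefore extends this limit to $\bar m=\infty$. Comparison with the constant masses $m_{\min}$ shows that $z/\EE_K(z)$ has a deterministic bound for small $z$.

Now apply Lemma~\ref{lem:sandwich} given $\M$, multiply by $z^2$ and take expectations. Since $\E[X_t^2]/t\to2D$, the middle term tends to $2D$ as $z\downarrow0$. By dominated convergence, the outer terms tend to $T/\sqrt{\bar mK_+}$ and $T/\sqrt{\bar mK_-}$. This proves~\eqref{eq:Dbounds}.
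\end{proof}

\end{document}
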